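# Stable reduction of curves in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the stable reduction of a curve over a number field can be computed in time polynomial in the size of its equation. The genus is unbounded and the residue characteristic is arbitrary. The output is the Berkovich skeleton with its edge lengths and marked residue curves. The conductor exponent, including its wild part, is also computable in polynomial time. The main geometric input is that each single component of the stable reduction has multiplicity one over an extension of polynomial degree, although the whole stable model may need an extension of superpolynomial degree.

## 1. Introduction

Let $K_0$ be a number field, $\mathfrak p$ a prime above $p$, and $K$ the completion. Let $\Phi\in K_0[x,y]$ be absolutely irreducible, and let $X$ be the smooth projective model of $\Phi=0$, of genus $g\ge2$. The plane curve may have arbitrary singularities. The *input size* is the bit length of $(K_0,\mathfrak p,\Phi)$, with $\Phi$ written densely and $p$ in binary.

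Helminck's thesis [H1] asks for fast algorithms for the skeleton of $X$. It treats tame covers of $\mathbb P^1$ with solvable Galois group. It leaves open the running time, wild covers, and nonsolvable covers.

**Previous results.**

- The proof of Deligne and Mumford [DM] is effective in principle, but uses the field of $3$- or $4$-torsion of the Jacobian. In genus two the reduction type is given by invariants [Li1].
- For tame covers it suffices to separate the branch points [LL]. This underlies the algorithms of [BW, DDMM, H1]. Helminck later removed solvability [H2] and solved the gluing problem once a suitable model of $\mathbb P^1$ is known [H3].
- In the wild case there are methods for covers of degree $p$ [LM, Os], including hyperelliptic curves at $2$ [FY, GP]. The proof of Arzdorf and Wewers [AW] is constructive for solvable covers and nonconstructive otherwise.
- Schwegele, Stern and Wewers [SSW] recently treated plane quartics in all residue characteristics, provided the reduction is not hyperelliptic.
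- At small primes, wild conductors have been computed from $3$-torsion in genus two and three [DD, LR].

To my knowledge, no polynomial bound on the running time was known for general curves.

**Theorem A.** *There is a Las Vegas algorithm, with expected running time polynomial in the input size, that computes the stable reduction of $X$ over $\overline K$. It outputs:*

1. *the dual graph $\Gamma$ and the length of each edge;*
2. *for each vertex, the normalized component, given by a plane equation over a finite field;*
3. *for each half-edge, the corresponding point of that component.*

*The algorithm can be made deterministic, with running time polynomial in the input size and $p$.*

**Theorem B.** *The conductor exponent of $\operatorname{Jac}X$ at $\mathfrak p$ is computable within the same bounds.*

**Theorem C.** *There is an absolute constant $C$ with the following property. For every curve of genus $g\geq 2$ over a finite extension $K/\mathbb Q_p$, each component of the stable reduction is Galois invariant and has multiplicity one over some extension of $K$ of degree at most $(g[K:\mathbb Q_p])^C$.*

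Theorem C is a polynomial form of Epp's theorem [Ep] for these components. It fails for the stable model as a whole. Take $y^2=\prod_\ell(x^\ell-p)$, where $\ell$ runs over the odd primes up to $z<p$. The genus is $O(z^2)$. Over a field of stable reduction, inertia acts on the roots through a $2$-group, so the degree of that field is divisible by $\prod\ell=e^{(1+o(1))z}$.

Our algorithm therefore never constructs a field of stable reduction. It works with at most two components at a time. Sections 3 and 4 bound the fields needed for one component. Sections 5 and 6 find the components and edges up to conjugacy. Section 7 names all their conjugates consistently. The exponents are large, and we make no claim of practicality.

## 2. Preliminaries

### Computation

A quantity is *small* if it is bounded by an effectively computable polynomial in the input size. An object is small if its bit length is. A *valued number field* is a number field with a prime above $p$. We use the following standard polynomial-time operations.

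- Factoring and adjoining roots over number fields; computing $p$-maximal orders, primes above $p$, valuations and residues; linear algebra over these rings [Le, BuL].
- Puiseux expansions [Ch], and hence zeros and values of functions and Riemann–Roch spaces. For the last, write a function as $h(x,y)/q(x)$ with $q$ known and $\deg h$ small, and impose linear conditions at each place.
- Places, local expansions and genera of function fields over finite fields [He].

Randomness is used only to construct finite fields and to factor polynomials over them. A bounded number of these operations takes small objects to small objects.

### Geometry

Normalize $v(p)=1$ and put $k=\overline{\mathbb F}_p$. For a $p$-adic field $L$, let $k_L$ be its residue field, $G_L$ its absolute Galois group, and $\breve L$ its completed maximal unramified extension. Put $I=G_{\breve K}$. Let $X^{\rm an}$ be the Berkovich curve over $\mathbb C_p$. We use the following facts [BL, BPR, Li2].

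**(G1)** A type 2 point $\eta$ is a valuation $v_\eta$ whose residue field is the function field of a smooth projective $k$-curve $T_\eta$. The directions at $\eta$ are the points of $T_\eta$. For $L$ finite over $K$ or $\breve K$ we have $X_L^{\rm an}=X^{\rm an}/G_L$. The *multiplicity*
$$m_L(\eta)=[v_\eta(L(X)^\times):v(L^\times)]$$
is that of the corresponding component in any regular model of $X_L$ containing it. Suppose $k_L=k$, and $G_L$ fixes $\eta$ and acts trivially on $T_\eta$. Then $T_\eta$ is purely inseparable over that component, so the two have the same geometric genus.

**(G2)** A finite nonempty set $S$ of type 2 points determines a model $\mathcal X_S$ with reduced special fibre, whose components correspond to $S$. Closed points of this fibre correspond to connected components of $X^{\rm an}\smallsetminus S$. Smooth points correspond exactly to open discs, and nodes to open annuli.

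**(G3)** Call a direction at $\eta$ *essential* if the component of $X^{\rm an}\smallsetminus\{\eta\}$ that it enters is not an open disc. Then $\eta$ is a vertex of $\Gamma$ if and only if
$$2g(T_\eta)-2+\#\{\text{essential directions}\}>0 .$$
In that case the essential directions are its half-edges. No vertex lies in an open disc or open annulus.

**(G4)** The curve $X$ has stable reduction over the fixed field of the subgroup of $I$ acting trivially on the stable special fibre [Li2, §10.4]. So does $X$ with any rational marked points.

### General residue classes

Let $x$ be a nonconstant function of degree $d$ on $X$. Identify the closed disc $D(a,r)=\{v(x-a)\ge r\}$, $r\in\mathbb Q$, with its type 2 point. Call an open disc $W\subset\mathbb A^1$ of rational radius *bad* if $x^{-1}(W)$ is not a disjoint union of open discs.

Choose $c$ with $v(c)=r$ and put $t=(x-a)/c$. Each $\beta\in k$ gives a residue disc $W_\beta=\{\bar t=\beta\}$. Call $\beta$ *general* if $W_\beta$ is not bad and, for every $\eta$ above $D(a,r)$, no nontrivial automorphism of $T_\eta$ over $k(\bar t)$ fixes a point above $\beta$.

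**Lemma 2.1.** *A family of pairwise disjoint bad discs has at most $2g+d$ members. At most $4g+3d$ values $\beta$ are not general. In particular, every $\beta$ of degree greater than $4g+3d$ over $k_{K(a,c)}$ is general.*

*Proof.* Above each bad disc $W_i$ choose a component $Z_i$ that is not a disc. At most $g$ of the $Z_i$ contain a loop or a point of positive genus. Each of the remaining ones, say $n$ in number, has at least two ends. Remove from each a type 3 point on an arc joining two ends.

This leaves at least $n+1-g$ connected components. Each contains a pole of $x$, because the path from the boundary of $W_i$ to $\infty$ avoids all $W_j$ and lifts to $X^{\rm an}$. Hence $n+1-g\le d$, which gives the first claim.

A fixed point as in the definition is a ramification point of the separable part of $T_\eta\to\mathbb P^1$. By Riemann–Hurwitz these maps have at most $2g+2d$ branch points in total. Finally, the non-general values form a $G_{K(a,c)}$-stable set. ∎

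## 3. Vertices have centres of small degree

Let $L/\breve K$ be finite and mark $n$ distinct points of $X(L)$. Call a direction at a divisorial point $w\in X_L^{\rm an}$ *live* if the component of $X_L^{\rm an}\smallsetminus\{w\}$ that it enters contains a marked point, contains a point of positive genus, or has a loop in its closure. The next lemma is a version of the counting argument of Artin and Winters [ArW].

**Lemma 3.1.** *If $w$ has positive genus or three live directions, its multiplicity is at most $2(2g-2+n)$.*

*Proof.* Take a regular strict normal crossings model in which $w$ is a component $E_w$ and the marked sections are disjoint. For a component $E$, let $m_E$ be its multiplicity and let $\operatorname{val}E$ count its intersections with other components and with the sections. Adjunction gives
$$\sum_E m_E(2g_E-2+\operatorname{val}E)=2g-2+n>0. \tag{1}$$

A *twig* is a maximal chain $E_1,\dots,E_s$ of unmarked rational components with $\operatorname{val}E_1=1$ and $\operatorname{val}E_i=2$ for $i>1$. Directions into twigs are not live, and $E_w$ is not in a twig. Contract $(-1)$-curves in twigs until none remain.

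Now $m_2\ge2m_1$ and $m_{i+1}\ge 2m_i-m_{i-1}$ along each twig. So the component carrying the twig has multiplicity at least $2m_1$. The twig contributes $-m_1$ to (1).

Suppose $E$ is not in a twig and carries $\tau$ twigs. Put $\lambda=\operatorname{val}E-\tau$. Together with its twigs, $E$ contributes at least
$$m_E\,(2g_E-2+\lambda+\tau/2).$$
If $E\neq E_w$, then $E$ meets another component outside the twigs, so $\lambda\ge1$. If also $g_E=0$ and $\lambda=1$, maximality of twigs forces $\tau\ge2$. Thus this contribution is nonnegative.

For $E_w$ the bracket is at least $1/2$, since the case $g_E=1$, $\operatorname{val}E=0$ is excluded by (1). ∎

For a vertex $\eta$ of $\Gamma$, let $N_\eta\subset I$ be the subgroup that fixes $\eta$ and acts trivially on $T_\eta$. Then
$$[I:N_\eta]=O(g^5). \tag{2}$$
Indeed, $\Gamma$ has $O(g)$ vertices and half-edges. A curve of genus $h\ge2$ has $O(h^4)$ automorphisms [St], a pointed curve of genus one has at most $24$, and a three-pointed line has only the identity.

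**Proposition 3.2.** *Every vertex $\eta$ satisfies $m_K(\eta)\le g^{O(1)}$. There is a bound $N=[K:\mathbb Q_p]^2g^{O(1)}$ such that $x(\eta)=D(a,r)$, where $[\mathbb Q_p(a):\mathbb Q_p]\le N$ and $r$ has denominator at most $N^2$.*

*Proof.* If $g(T_\eta)>0$, apply Lemma 3.1 over the fixed field of $N_\eta$, using (G1).

Otherwise choose three half-edges at $\eta$. For each one that is a bridge, choose a vertex beyond it that has positive genus or lies on a cycle. Such a vertex exists by stability. Let $H$ be the intersection of $N_\eta$ with the groups $N_{\eta'}$ of the chosen vertices.

If an edge on a cycle is fixed pointwise by $H$, its image in $\Gamma/H$ has connected complement, so it still lies on a cycle. The three half-edges therefore give three distinct live directions over the fixed field of $H$. Lemma 3.1 and (2) bound $m_K(\eta)$.

Now let $\xi=x(\eta)$ and write $v_\xi(\mathbb Q_p(x)^\times)=\frac1e\mathbb Z$. Then $e\le[K:\mathbb Q_p]\,m_K(\eta)$, and $\xi$ has at most $2g[K:\mathbb Q_p]$ conjugates over $\mathbb Q_p$.

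Choose $a$ in the disc $\xi$ of minimal degree $n$ over $\mathbb Q_p$. A nonzero $h\in\mathbb Q_p[x]$ of degree less than $n$ has no zero in the disc. Hence $v(h(a))=v_\xi(h)$, and $h(a')/h(a)$ has residue $1$ for every $a'$ in the disc. The first fact shows that the ramification index of $\mathbb Q_p(a)$ divides $e$. The second shows that the stabilizer of $\xi$ acts trivially on the residue field of $\mathbb Q_p(a)$. So $n\le 2g[K:\mathbb Q_p]e$.

Let $\varphi$ be the minimal polynomial of $a$, with $j\geq1$ roots in the disc. Let $\psi\in\mathbb Q_p(a)[x]$ be the factor formed by its other roots. Then $v_\xi(\varphi)=jr+v(\psi(a))$, so $r\in\frac1{je}\mathbb Z$. ∎

## 4. An explicit field for one component

Let $\Omega_B$ be the compositum of all extensions of $\breve{\mathbb Q}_p$ of degree at most $B$. The following is a quantitative form of an estimate of Tate [Ta].

**Lemma 4.1.** *Given $B\geq2$ and $0<\varepsilon<1$, there is an explicit totally ramified $F/\mathbb Q_p$ of degree $(B/\varepsilon)^{O(1)}$ with the following property. For all finite extensions $\breve F\subset M\subset L\subset\Omega_B\breve F$, the different satisfies $v(\mathfrak d_{L/M})\le\varepsilon$.*

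*Proof.* It suffices to treat $M=\breve F$. If $p>B$, then $L/\breve F$ is tame, and $F=\mathbb Q_p(p^{1/m})$ with $m\ge1/\varepsilon$ works.

Let $p\le B$. For a finite extension $E/\breve{\mathbb Q}_p$, let $n_E(u)$ be the size of the orbits of the upper ramification group $G^u$ on the embeddings of $E$. The conductor–discriminant formula gives
$$v(\mathfrak d_{E/\breve{\mathbb Q}_p})=\int_{-1}^\infty\Bigl(1-\frac1{n_E(u)}\Bigr)du .$$
If $E$ has degree at most $B$, this is at most $1+\log_pB$ [Se, III §6]. Hence $G^u$ acts trivially on $\Omega_B$ for $u>u_0:=1+2\log_pB$.

Take $F=\mathbb Q_p(\zeta_{p^s})$. For $u>u_0$ we have $n_L(u)=n_{\breve F}(u)$. For $u\le u_0$ we have $n_{\breve F}(u)\ge p^{s-u_0-1}$. Therefore
$$v(\mathfrak d_{L/\breve F})=\int_{-1}^{u_0}\Bigl(\frac1{n_{\breve F}}-\frac1{n_L}\Bigr)du\le (u_0+1)\,p^2B^2p^{-s}.$$
Choose the least $s$ making this at most $\varepsilon$. ∎

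**Theorem 4.2.** *Let $\eta$ lie above $D(a,r)$. Let $P$ lie in an open disc attached to $\eta$ above a general value of $\bar t$. Let $K'/K$ be a finite extension containing $a$ and $c$, with $P\in X(K')$ and absolute ramification index $e$.*

*Then there is an explicit $F$ of degree $(gde)^{O(1)}$ such that $\eta$ is Galois invariant and has multiplicity one over $M=K'F$.*

*Proof.* The group $G_{K'}$ fixes $P$, hence $\eta$. Its inertia subgroup acts on $T_\eta$ over $k(\bar t)$ and fixes the direction of $P$. By generality it acts trivially.

Let $U$ be a disc attached to $\eta$ above any other general value. It is stable under inertia. We shall show that $U$ contains an $\breve M$-point. This suffices: on a regular model containing $\eta$, all but finitely many of these points specialize to the component $\eta$, and a section meets only components of multiplicity one.

Choose $Q\in U$ with $t(Q)\in\breve K'$. It has degree at most $d$ over $\breve K'$. Let $z$ be a coordinate identifying $U$ with the open unit disc, with $z(Q)=0$.

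*Step 1: the conjugates of $Q$ are close to $Q$.* Let $Q'\ne Q$ be a conjugate over $\breve K'$, and put $\delta=v(z(Q'))>0$. Let $\eta'$ be the type 2 point of the disc $\{v(z)\ge\delta\}$. It separates $P$, $Q$ and $Q'$. By Lemma 3.1, its multiplicity over $\breve K'(Q,Q')$ is at most $4g+2$.

On $U$, the function $t-t(Q)$ is a unit times a Weierstrass polynomial of degree at most $d$. So $0<v_{\eta'}(t-t(Q))\le d\delta$. This valuation has denominator at most $ed^2(4g+2)$. Hence
$$\delta\ge\gamma:=\frac1{e\,d^3(4g+2)}. \tag{3}$$

*Step 2: an approximate coordinate over $\breve M$.* Choose $Q''$ in the same way as $Q$, above a third general value. By (2), there is $B=(gde)^{O(1)}$ such that $\Omega_B$ contains $\breve K'(Q,Q'')$ and the fixed fields of the groups in (2). Take $F$ from Lemma 4.1 with $\varepsilon=\gamma/3$. It does not depend on $U$.

By (G4), the marked curve $(X;P,Q,Q'')$ has a stable model over a finite Galois extension $L/\breve M$ inside $\Omega_B\breve F$. The point $\eta$ is a component of this model, and $U$ is the formal fibre of a smooth point. So we may take $z\in L(X)$.

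Let $(b_i)$ be an integral basis of $L/\breve M$ with $b_1=1$, and let $(b_i^*)$ be its trace dual. Then $v(b_i^*)\ge-\varepsilon$ and
$$z=\sum_ib_i^*\operatorname{Tr}(b_iz).$$
Each $\operatorname{Tr}(b_iz)\in\breve M(X)$ is bounded by $1$ on $U$. Differentiating at $Q$, we see that one of them, say $f$, satisfies
$$\lambda:=v\Bigl(\frac{df}{dz}(Q)\Bigr)\le\varepsilon .$$
For every $\rho>\lambda$, the function $f$ maps $U_\rho=\{v(z)\ge\rho\}$ bijectively onto $D(f(Q),\rho+\lambda)$.

*Step 3: averaging.* By (3), all conjugates of $f(Q)$ over $\breve M$ lie in $D(f(Q),\gamma+\lambda)$. Since $\operatorname{Tr}b_1^*=1$, the element $b=\operatorname{Tr}(b_1^*f(Q))\in\breve M$ satisfies
$$v(b-f(Q))\ge\gamma+\lambda-\varepsilon .$$
Put $\rho=\gamma-\varepsilon>\lambda$. There is a unique point of $U_\rho$ at which $f=b$. The disc $U_\rho$ is Galois stable by (3), because any two coordinates on $U$ define the same distances. So this point is $\breve M$-rational. ∎

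**Proof of Theorem C.** Take for $x$ a ratio of two independent regular differentials, so $d\le2g-2$. Adjoin $a$ and $c$ as in Proposition 3.2. Adjoin a lift of a value $\beta$ of degree $4g+3d+1$, and a point $P$ above it in a disc attached to $\eta$. Apply Lemma 2.1 and Theorem 4.2. ∎

**Base change.** Suppose $\eta$ is $G_M$-invariant with $m_M(\eta)=1$. The residue field $\kappa_\eta$ of $v_\eta$ on $M(X)$ then has constant field $k_M$, which is perfect. It follows that multiplicity one persists in every finite extension, and that $\kappa_\eta\otimes k=k(T_\eta)$.

Let $S$ be a finite set of such points and $V\subset M(X)$ a finite-dimensional subspace. Put
$$\Lambda=\{h\in V: v_\eta(h)\ge0\text{ for all }\eta\in S\}.$$
Then $\Lambda\otimes k_M$ injects into $\prod\kappa_\eta$, and it still does so after tensoring with $k$. So the formation of $\Lambda$ commutes with base change to $\mathbb C_p$.

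## 5. Computing at one or two points

From now on $x$ is the plane coordinate, and after a linear change $\Phi$ is monic in $y$.

A *chart* for $\eta$ consists of a small valued number field $M\supset K_0$ and small $a,c,P$ over $M$, as in Theorem 4.2, such that $\eta$ has multiplicity one over the completion of $M$. We enlarge its residue field by a small degree whenever needed.

Given a small pair $(a,r)$, adjoin $c$, then an integral $b$ whose residue has degree $4g+3d+1$ over $k_{K(a,c)}$, then a point $P$ with $t(P)=b$, and finally a generator of $F$. Running through the choices of $P$ gives charts for all points above $D(a,r)$, up to conjugacy over $K(a,c)$.

**Proposition 5.1.** *The following take polynomial time.*

(a) *Given a chart for $\eta$, compute $T_\eta$, its essential directions, and the valuation and reduction of any small function. In particular, decide whether $\eta$ is a vertex.*

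(b) *Given charts over the same field for vertices $\eta_1,\eta_2$, decide whether $\eta_1=\eta_2$, and if so identify the two presentations of the residue curve.*

(c) *Given also half-edges $q_i$ at $\eta_i$, decide whether they form an edge, and if so compute its length.*

*Proof.* Let $S$ consist either of one point or of two distinct vertices, with charts over $M$. Let $U_i$ be the disc containing $P_i$, and put $A=\sum P_i$. Define
$$\Lambda_j=\{h\in H^0(X_M,jA):v_\eta(h)\ge0\text{ for all }\eta\in S\}.$$
After base change this is $H^0(\mathcal X_S,jA)$. The section $P_i$ meets the special fibre $\bar X$ of $\mathcal X_S$ at a smooth point of its component $\bar X_i$.

*Vanishing.* If $J\subset\mathcal O_{\bar X}$ is an ideal of colength $l$, then $H^1(\bar X,J(jA))=0$ for $j\ge2g+l$.

To see this, filter $J$ with graded pieces that are nonzero ideals $J_i$ on the $\bar X_i$. We have $\chi(J_i)\le1$ and $\sum\chi(J_i)=1-g-l$, so $\chi(J_i)\ge-g-l$. If $H^1(J_i(jP_i))\neq0$, then $J_i(jP_i)$ embeds in the dualizing sheaf of $\bar X_i$. This forces $\chi(J_i)+j\le g-1$, so $j<2g+l$.

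Consequently $\Lambda_j\otimes k=H^0(\bar X,jA)$ for $j\ge2g$, and $\Lambda_{2g+2}$ embeds $\bar X$.

*Computing $\Lambda_j$.* For each $i$ take $j+4g+3d+3$ values $a_i+c_ib$, with the $b$ integral and of distinct residues. Discard those lying in one of the discs $x(U_{i'})$. Each such disc meets at most one residue class of $x(\eta_i)$. Otherwise it would contain $x(\eta_i)$, and a vertex would lie in an open disc.

Let $Z$ be the set of points of $X$ above the remaining values. We claim that
$$\Lambda_j=\{h\in H^0(X_M,jA): v(h(Q))\ge0\text{ for all }Q\in Z\}. \tag{4}$$
The inclusion $\subset$ holds because $Z$ avoids the $U_i$. Conversely, let $h\notin\Lambda_j$. Multiply $h$ by a positive power of a uniformizer to get $h'\in\Lambda_j$ with nonzero reduction on some $T_{\eta_i}$. This reduction has at most $j$ zeros, while $Z$ meets discs in more than $j$ directions at $\eta_i$. So $h'(Q)$ is a unit for some $Q\in Z$, and $v(h(Q))<0$.

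Condition (4) says that $h$ is integral in each of a small number of fibre algebras, each of degree at most $d$ over $M$. This is linear algebra, and it requires no compositum of the fibres.

*Proof of (a).* Choose $f\in\Lambda_{2g+1}$ and $f'\in\Lambda_{2g+2}$ whose reductions have poles of exactly these orders. The orders are coprime, so $\bar f$ and $\bar f'$ generate $\kappa_\eta$. Linear algebra in the spaces $\Lambda_j\otimes k_M$ gives their relation, and expresses every other reduction rationally in them.

Given a function $\psi$, Riemann–Roch provides $h\ne0$ with $h,\psi h\in H^0(jP)$ for $j=2g+\deg\psi$. Their coordinates in a basis of $\Lambda_j$ give the valuation and reduction of $\psi$.

By (G2), the essential directions are the points at which $T_\eta\to\bar X$ fails to be injective or immersive. They lie above the singular points of the plane model $(\bar f,\bar f')$. We test these candidates using a basis of $\Lambda_{2g+2}$.

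*Proof of (b).* The function $f$ of the first chart has the same degree as its reduction. So $\eta_1$ is the only point at which $f$ has valuation zero and nonconstant reduction. Test this at $\eta_2$ using (a). If it holds, reduce $f$ and $f'$ in the second chart.

*Proof of (c).* Take $S=\{\eta_1,\eta_2\}$, using one chart if the vertices coincide. By (G2) and (G3), distinct half-edges $q_1,q_2$ form an edge exactly when they are the branches of a node of $\bar X$. In the embedding by $\Lambda_{2g+2}$, this means that they have the same image, no other point has that image, and their tangent vectors are independent. We test this using (a).

Suppose they form a node, with complete local ring $\mathcal O[[u,u']]/(uu'-\varpi)$. The length is $\ell=v(\varpi)$. Choose $h_1,h_2\in\Lambda_{2g+2}$ whose reductions have linear parts $\alpha_iu+\beta_iu'$ at the node, with all four coefficients nonzero and $\beta_1/\alpha_1\ne\beta_2/\alpha_2$. These conditions can be checked on the two branches.

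On the annulus,
$$u\,\frac{dh_i}{du}=\alpha_iu(1+\cdots)-\beta_iu'(1+\cdots),$$
where the coefficients have been lifted and the dots have positive valuation. By its Newton polygon this function has a zero $Q_i$. At any zero, $u(Q_i)^2/\varpi$ has residue $\beta_i/\alpha_i$.

Thus $u$ and $u'$ have valuation $\ell/2$ at both points, and $v(u(Q_1)-u(Q_2))=\ell/2$. A basis of $\Lambda_{2g+2}$ generates the same complete local ring as $u$ and $u'$. So, with $h$ running over this basis,
$$\ell=2\min_h\,v\bigl(h(Q_1)-h(Q_2)\bigr).$$
We find $Q_i$ among the zeros of $dh_i$ by computing their specializations. ∎

## 6. Finding the vertices

**Lemma 6.1.** *After rescaling $x$ by a power of $p$ with small exponent, there is a small $R$ such that every vertex maps to some $D(a,r)$ with $v(a)\ge0$ and $0\le r\le R$.*

*Proof.* Let $\Delta(x)$ be the discriminant of $\Phi$. We use the effective Eisenstein theorem [DR, Sch]: there is a small $R_1$ such that the Puiseux expansions of $y$ at $\infty$, and at each root $b$ of $\Delta$, converge for $v(x)<-R_1$ and $v(x-b)>R_1$ respectively. These expansions identify the preimages of these regions with unions of open discs.

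For $a$ outside these regions, $v(\Delta(a))$ is small. By Hensel's lemma, $\Phi$ splits completely on $\{v(x-a)>R_2\}$ for a small $R_2\ge R_1$ independent of $a$. No vertex lies in an open disc, so every vertex has $v(a)\geq -R_1$ and $-R_1\le r\le R_2$. ∎

The next lemma keeps degrees and heights from growing during the search. It is modelled on MacLane's key polynomials.

**Lemma 6.2 (rounding).** *Let $\alpha$ be small and integral, let $0\le r<R$, and put $W=\{v(x-\alpha)>r\}$. Suppose $W$ contains a point of degree at most $N$ over $\mathbb Q_p$.*

*Then we can find in polynomial time a point of $W$ that is a root of a monic polynomial of degree at most $N$ with integer coefficients in $[0,p^{N(R+1)})$.*

*Proof.* For each $j\le N$, solve linear congruences to find a monic $\varphi_j$ of degree $j$, with such coefficients, maximizing $\min\{v(\varphi_j(\alpha)),N(R+1)\}$. Test all roots of all the $\varphi_j$.

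To see that this succeeds, let $a\in W$ have minimal degree $j$, with minimal polynomial $\varphi$. Choose a closed disc $\xi=D(\alpha,r')$ containing $a$, with $r<r'\le r+1$. Put $\mu=v_\xi(\varphi)\le N(R+1)$. Since $v(\varphi(\alpha))\ge\mu$, we have $v(\varphi_j(\alpha))\ge\mu$.

Suppose $\varphi_j$ has no root in $\xi$. Then $v_\xi(\varphi_j)\ge\mu$. The polynomial $\varphi-\varphi_j$ has degree less than $j$, so it too has no root in $\xi$. After division by a constant of valuation $\mu$, both therefore have constant reduction. So $\varphi$ has constant nonzero reduction, contradicting $\varphi(a)=0$. ∎

Let $\mathcal R$ be the set of rationals in $[0,R]$ with denominator at most $N^2$. It is small. Write $r^+$ for the successor of $r$ in $\mathcal R$.

**The search.** Start with $(a,r)=(0,0)$. Process each pair $(a,r)$ as follows.

1. Construct charts for the points above $D(a,r)$. Record those that are vertices, with their half-edges.
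2. If $r<R$, collect the finite values $\beta=\bar t(q)$ at all essential directions $q$ of all these points. Keep one value from each conjugacy class over $k_{K(a,c)}$.
3. For each kept $\beta$, choose $\alpha\in W_\beta$ and run the procedure of Lemma 6.2. If it returns a point $a'$, process $(a',r^+)$, retaining only the valued field $K_0(a')$.

**Proposition 6.3.** *The search takes polynomial time and records every vertex of $\Gamma$ up to $G_K$-conjugacy.*

*Proof.* Lemma 6.2 bounds the size of every processed pair independently of its depth. So each pair takes polynomial time.

Each disc $W_\beta$ in step 2 is bad. Otherwise the component of its preimage entered by $q$ would be an open disc and a component of $X^{\rm an}\smallsetminus\{\eta\}$.

Choose embeddings into $\overline K$ successively down the search tree. By induction, the discs $W_\beta$ arising at a fixed level $r$ are pairwise disjoint. Lemma 2.1 shows that each level has at most $2g+d$ pairs. This bounds the running time.

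Now let $\eta^*$ be a vertex, and write $x(\eta^*)=D(a^*,r^*)$ as in Proposition 3.2. Then $r^*\in\mathcal R$. We claim that at every level $r\le r^*$ some processed disc $D(a,r)$ contains a conjugate of $a^*$. This holds for $r=0$.

Suppose it holds at $r<r^*$. After conjugating, $x(\eta^*)$ lies in some $W_\beta$. Any end of the component of $x^{-1}(W_\beta)$ containing $\eta^*$ is an essential direction, by (G3). So, after a further conjugation, $\beta$ is kept in step 2.

Rounding succeeds because $a^*\in W_\beta$. Both $a'$ and $a^*$ have degree at most $N$ over $\mathbb Q_p$. Hence $v(a'-a^*)$ is infinite or has denominator at most $N^2$. It exceeds $r$, so it is at least $r^+$. This proves the claim. At level $r^*$, a conjugate of $\eta^*$ is recorded. ∎

## 7. Naming conjugates without a splitting field

To write down $\Gamma$ we must list all conjugates of the recorded half-edges and know how each pair is related. Their compositum may be too large to construct. We avoid it with effective versions of Deligne's close local fields [De] and the Katz–Gabber extension [Ka].

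Fix an explicit model of $k$. For each small prime $\ell$, construct a tower of extensions of $\mathbb F_p$ of $\ell$-power degree. Realize each $\mathbb F_{p^f}$ with $f$ small as a tensor product of members of these towers.

**Proposition 7.1.** *Consider a small diagram of completions $L_i$ of small valued number fields, with embeddings between them. In polynomial time we can construct a diagram of finite sets isomorphic to the diagram of the sets $\operatorname{Hom}_{\mathbb Q_p}(L_i,\overline{\mathbb Q}_p)$, together with the induced embeddings $k_{L_i}\to k$.*

*Proof.* Let $n$ bound the degrees. Add the maximal unramified subfields to the diagram. Their labels will record the residue embeddings.

*Step 1: passing to characteristic $p$.* Take $F$ from Lemma 4.1 with $B=n+1$ and $\varepsilon=1/4$, of degree $e\ge2$. Replace the fields $L_i$ by the factors of $L_i\otimes F$, and work over $F$.

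Write $\mathcal O_{L_i}=\mathcal O_F[\alpha_i]$, with minimal polynomial $f_i$. Then $v(f_i'(\alpha_i))\le1/4$, so distinct roots of $f_i$ differ by an element of valuation at most $1/4$.

Put $\mathbb K=\mathbb F_p((\pi))$, with $v(\pi)=1/e$. The isomorphism $\mathcal O_F/p\cong\mathbb F_p[[\pi]]/\pi^e$ extends to the tilting isomorphism $\mathcal O_{\mathbb C_p}/p\cong\mathcal O_{\mathbb C_p^\flat}/\pi^e$. Lift $f_i \bmod p$ to a monic polynomial $f_i^\flat$ over $\mathbb F_p[[\pi]]$. It defines a discrete valuation ring, because the quotient by $\pi^e$ is $\mathcal O_{L_i}/p$. Let $L_i^\flat$ be the fraction field.

Hensel's lemma matches the roots of $f_i$ bijectively with those of $f_i^\flat$, to precision $3/4$. Suppose an embedding sends $\alpha_i$ to $h(\alpha_j)$. Newton's iteration starting from $h^\flat(\alpha_j^\flat)$ then gives an embedding $L_i^\flat\to L_j^\flat$ compatible with these bijections. So we may work with separable extensions $L/\mathbb K$ of degree at most $n$ and small discriminant valuation.

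*Step 2: removing the tame part.* Put $\mathbb K_{f,m}=\mathbb F_{p^f}((\pi^{1/m}))$ for $m\mid p^f-1$. We claim that for each $L$ there are $f,m\le n^{O(1)}$ such that the Galois group of $\mathbb K_{f,m}$ acts on the embeddings of $L$ through a $p$-group.

First choose $f,m$ so that $\mathbb K_{f,m}$ contains the maximal tame subextension of $L$. Its Galois group then preserves each orbit $O$ of the wild inertia group. Let $G_1$ be the image of wild inertia in $\operatorname{Sym}(O)$.

Let $\sigma$ be an element of order prime to $p$ in the image of this Galois group in $\operatorname{Sym}(O)$. We show that its order is at most $|O|$. By Schur–Zassenhaus it fixes a point of $O$. Let $H\subset G_1$ be the stabilizer of that point, and let $G_1\supset G_2\supset\cdots$ be the lower exponent-$p$ central series.

The quotients $HG_j/HG_{j+1}$ are $\mathbb F_p$-vector spaces whose orders multiply to $|O|$. An automorphism of a finite vector space $V$ has order at most $|V|$. So some $\sigma^b$ with $1\le b\le|O|$ acts trivially on all these quotients. By coprime action, the centralizer of $\sigma^b$ in $G_1$ is transitive on $O$. Since $\sigma^b$ has a fixed point, it is trivial.

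Now multiply $m$ by at most $n$, adjusting $f$, to kill tame inertia on $O$. Then multiply $f$ by at most $n$ to kill the prime-to-$p$ part of Frobenius. Since $\mathbb K_{f,m}/\mathbb K$ is Galois, the same field works for every orbit. This proves the claim. The algorithm tries all small pairs $(f,m)$.

*Step 3: a normal form.* Write $\mathbb K_{f,m}=\mathbb F_q((s))$, and let $\phi$ be the $p$-th power map of $L\otimes\mathbb F_q((s))$. We seek a basis in which $\phi$ has an upper unitriangular matrix with entries in $\mathbb F_q[s^{-1}]$.

If $p>n$, the algebra is split. We find its idempotents by root finding. So assume $p\le n$.

A representation of a $p$-group over $\mathbb F_p$ is unipotent. By the equivalence between such Galois representations and étale $\phi$-modules, we obtain a unitriangular basis by repeatedly finding a nonzero $\phi$-fixed vector and passing to the quotient.

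This takes polynomial time. Start with the power basis. The matrix $A$ of $\phi$ is integral, and $\delta=\operatorname{ord}_s\det A$ is small. A nonzero solution of $u=A\phi(u)$ has order between $-\delta$ and $0$. The map $u\mapsto u-A\phi(u)$ is bijective on vectors divisible by $s$. So solving the equation is $\mathbb F_p$-linear algebra of small dimension, with a loss of at most $p\delta$ digits. The quotient by the saturated line again has an integral matrix with determinant of order at most $\delta$. The losses add over at most $n$ steps.

We now have a unitriangular matrix $A$ with small pole order. Solve
$$A\,\phi(U)=UA_0$$
for unitriangular $U$ and $A_0$, with off-diagonal entries in $s\mathbb F_q[[s]]$ and $\mathbb F_q[s^{-1}]$ respectively. By induction on $j-i$, the $(i,j)$ equation reads
$$U_{ij}-U_{ij}^p+(A_0)_{ij}=\text{known}.$$
It has a unique solution, since $u\mapsto u-u^p$ is bijective on $s\mathbb F_q[[s]]$. The poles of $A_0=U^{-1}A\phi(U)$ are no worse than those of $A$, so precision losses are again additive. This gives the required basis.

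*Step 4: specializing.* Put
$$\mathbb K^t=\bigcup\mathbb K_{f,m},\qquad \mathcal A=\bigcup\mathbb F_{p^f}[\pi^{-1/m}].$$
Let $\mathcal A_L\subset L\otimes\mathbb K^t$ be the $\mathcal A$-span of the basis from Step 3.

If $u\in\mathbb K^t$ and $u^p-u\in\mathcal A$, then $u\in\mathcal A$. By induction on the rank, every $\phi$-fixed vector of a unitriangular $\phi$-module over $\mathcal A$ has coordinates in $\mathcal A$. Tensor products and Hom modules of unitriangular modules are unitriangular. Hence every $\phi$-equivariant linear map preserves these lattices.

It follows that $\mathcal A_L$ is an $\mathcal A$-algebra, independent of the choices and functorial in $L$. It is finite étale, because $\det A_0=1$. Its structure constants and the matrices of our embeddings are polynomials of small degree in some $\pi^{-1/m}$ with $m$ small. So we can compute them exactly.

Specialize $\mathcal A\to k$ by $\pi^{-1/m}\mapsto0$. Extend this map to the integral closure of $\mathcal A$ in $\overline{\mathbb K}$. Étaleness gives bijections, functorial in $L$,
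$$\operatorname{Hom}_{\mathbb K}(L,\overline{\mathbb K})\cong\operatorname{Hom}_k(\mathcal A_L\otimes_{\mathcal A}k,\;k).$$
The right side is computed by factoring over small finite fields. For unramified $L$ it is $\operatorname{Hom}(k_L,k)$. ∎

## 8. Proofs of Theorems A and B

**Proof of Theorem A.** Run the search of §6. It gives a small list of charts for vertices, each with a chosen half-edge if the vertex has any. Enlarge the residue fields so that these half-edges are rational, and let $M_i$ be the resulting completed fields. Every vertex and half-edge of $\Gamma$ is the image of a listed one under some $K$-embedding $M_i\to\overline K$.

Apply Proposition 7.1 to the diagram consisting of $K$, the $M_i$, and all factors of the algebras $M_i\otimes_KM_j$. These factors are completions of small valued number fields. Keep the labels above one chosen embedding of $K$.

A pair of labels of $M_i$ and $M_j$ is a label of exactly one factor of $M_i\otimes_KM_j$. In that factor, Proposition 5.1 decides whether the two labels give the same vertex, the same half-edge, or opposite halves of an edge. It also computes the edge length.

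This constructs the metric graph $\Gamma$. Choose one label for each vertex and take its curve $T_\eta$. Transport the half-edges to this curve using Proposition 5.1(b) and the residue embeddings. There are only a small number of pairs, so the total time is polynomial. ∎

**Proof of Theorem B.** Write $\mathfrak a$ for the Artin conductor, and take cohomology with coefficients in $\mathbb Q_\ell$, $\ell\neq p$. Put $V=\bigoplus_\eta H^1(T_\eta)$.

As a representation of $I$, the cohomology $H^1(X_{\overline K})$ has semisimplification $V\oplus H^1(\Gamma)^{\oplus2}$. Its invariants are those of the stable special fibre, so they have dimension $\dim V^I+\dim H^1(\Gamma)^I$ (see [BW]). The conductor exponent is therefore
$$\mathfrak a(V)+2\,\mathfrak a(H^1(\Gamma))+\dim H^1(\Gamma)^I .$$
In the representation ring,
$$H^1(\Gamma)=[\text{half-edges}]-[\text{edges}]-[\text{vertices}]+1 .$$
Two labels of $M_i$ are $I$-conjugate exactly when their residue embeddings agree. So we know all the $I$-orbits, and hence $\dim H^1(\Gamma)^I$.

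It remains to compute $\mathfrak a(\operatorname{Ind}_H^I\rho)$. Here $H$ is the stabilizer of a vertex, edge or half-edge, and $\rho$ is trivial or $H^1(T_\eta)$. Represent this object by a label $\tau_0$ of some $M=M_i$, with uniformizer $\varpi$. The inertia group of $\tau_0M$ lies in $H$ and acts trivially on $\rho$.

Let $\tau=\sigma\tau_0$ run over the $I$-orbit of $\tau_0$. Put $\chi(\tau)=\operatorname{tr}\rho(\sigma)$ if $\sigma\in H$, and $\chi(\tau)=0$ otherwise. With $v_K$ the normalized valuation of $K$,
$$\mathfrak a(\operatorname{Ind}_H^I\rho)=[I:H]\sum_{\tau\ne\tau_0}v_K(\tau\varpi-\tau_0\varpi)\,\bigl(\dim\rho-\chi(\tau)\bigr). \tag{5}$$

This is the induction formula for conductors [Se, VI §2]. By transitivity of the different, the terms with $\sigma\notin H$ give $\dim\rho$ times the discriminant exponent of the fixed field of $H$. The other terms give the conductor of $\rho$, by Tate's formula for ramification numbers in a quotient [Se, IV §1, Prop. 3]. The proof of that formula does not need the top field to be Galois.

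Each valuation in (5) is computed in the factor of $M\otimes_KM$ belonging to $(\tau_0,\tau)$. For $\rho=H^1(T_\eta)$, Proposition 5.1(b) gives the automorphism of $T_\eta$ induced by $\sigma$. Its trace is $2g(T_\eta)$ if it is the identity. Otherwise, by the Lefschetz formula, the trace is $2$ minus the number of fixed points counted with multiplicity. All of this takes polynomial time. ∎
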